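# The minimax regret in Robbins' normal means problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax regret for estimating $n$ Gaussian means in a fixed dimension $d$, in both the empirical Bayes problem and the compound decision problem. For bounded means, both regrets equal $(1+o(1))\frac{d}{(d+1)!}(\log n/\log\log n)^{d+1}$. For subgaussian means they are of order $(\log n)^{d+1}$. Under an $s$-th moment constraint they are of order $n^{d/(d+s)}$, with no logarithmic factor. The estimators take one linearized likelihood step in the Fisher–Rao metric, and their regret is governed by the trace of the Ornstein–Uhlenbeck operator on a space of polynomials.

## 1. Introduction

We observe independent $X_i\sim N(\theta_i,I_d)$, $i=1,\dots,n$. Let $\operatorname{mmse}(G)$ be the Bayes risk under squared error for estimating one mean with prior $G$. Let $G_\theta$ be the empirical distribution of $\theta_1,\dots,\theta_n$. The regret of an estimator against the best separable rule is
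$$\operatorname{Reg}(\hat\theta;\theta)=\mathbb E\sum_i|\hat\theta_i-\theta_i|^2-n\operatorname{mmse}(G_\theta).$$
For a class $\mathcal G$ of distributions, the compound and empirical Bayes (EB) problems of Robbins [R51, R56] lead to
$$R^{\rm C}_n(\mathcal G)=\inf_{\hat\theta}\sup_{\theta:\,G_\theta\in\mathcal G}\operatorname{Reg}(\hat\theta;\theta),\qquad 
R^{\rm EB}_n(\mathcal G)=\inf_{\hat\theta}\sup_{G\in\mathcal G}\Big\{\mathbb E_G\sum_i|\hat\theta_i-\theta_i|^2-n\operatorname{mmse}(G)\Big\}.$$
Under $\mathbb E_G$ the means are i.i.d. from $G$. Since $\mathbb E_G\operatorname{mmse}(G_\theta)\le\operatorname{mmse}(G)$,
$$\text{the EB regret of }\hat\theta\text{ at }G\ \le\ \mathbb E_G\operatorname{Reg}(\hat\theta;\theta).\tag{1}$$

### Previous results

The following results are for $d=1$.

- **Lower bounds.** Polyanskiy and Wu [PW] proved $\Omega((\log n/\log\log n)^2)$ for bounded means and $\Omega(\log^2n)$ for subgaussian means, in both problems.
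- **Bounded priors, EB.** Chen and Wu [CW] matched the first bound up to a constant depending on the support. This improved the bound $O(\log^5n)$ of Jiang and Zhang [JZ].
- **Subgaussian priors, EB.** The best upper bound I know is $O(\log^2n\,(\log\log n)^2)$. It comes from inserting the sharp Hellinger rate of Hundrieser and Manole [HM] into the regret–Hellinger inequality of [CW].
- **Compound problem.** For light tails, [JZ] bound the excess *root* mean squared error by $O(n^{-1/2}\log^{5/2}n)$. Ignatiadis and Kankanala [IK] match this with a Bayes rule for bounded means. I know of no bound on $R_n^{\rm C}$ of smaller order than $\log^5n$ for these classes.
- **Moment classes, EB.** The rate is known up to logarithmic factors [JZ, SW].

For $d\ge2$, upper bounds with additional logarithmic factors appear in [SG, SGS]. The sharp Hellinger rate is due to Wang and Li [WL].

### New results

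Fix $d\ge1$ and $\sigma>0$. Let $B_h$ be the closed ball of radius $h$ about the origin, and let $\mathcal P(\Theta)$ be the set of distributions on $\Theta$. Put
$$\mathcal E_\alpha=\Big\{G:\int e^{(|\theta|/\sigma)^\alpha}dG\le2\Big\},\qquad 
\mathcal M_s=\Big\{G:\int(|\theta|/\sigma)^s\,dG\le1\Big\},\qquad c_d=\frac d{(d+1)!}.$$

**Theorem 1.** Let $R_n$ be either $R_n^{\rm C}$ or $R_n^{\rm EB}$. As $n\to\infty$, the following hold.

**(a)** If $\Theta\subset\mathbb R^d$ is compact with nonempty interior, then
$$R_n(\mathcal P(\Theta))\sim c_d\Big(\frac{\log n}{\log\log n}\Big)^{d+1}.$$
Also, if $1\le h=o(\sqrt{\log n})$, then $R_n(\mathcal P(B_h))\sim c_d\big(\log n/\log(h^{-2}\log n)\big)^{d+1}$.

**(b)** If $\alpha>2$, then $R_n(\mathcal E_\alpha)\sim c_d\big(\frac{\alpha}{\alpha-2}\cdot\frac{\log n}{\log\log n}\big)^{d+1}$.

**(c)** If $0<\alpha\le2$, then $R_n(\mathcal E_\alpha)\asymp(\log n)^{1+d/2+d/\alpha}$.

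**(d)** If $s>0$, then $R_n(\mathcal M_s)\asymp n^{d/(d+s)}$.

In one dimension, the minimax regret over any nondegenerate compact interval is therefore $(\frac12+o(1))(\log n/\log\log n)^2$, and the subgaussian regret is $\Theta(\log^2n)$. In particular, both Gaussian lower bounds of [PW] have the right order in both problems. The leading constants in (c) and (d) are not determined here.

The upper bounds in (c) and (d) come from inequalities that hold for every $\theta$. Let $\mathcal N(\theta,r)$ be the least number of balls of radius $r$ that cover $\{\theta_1,\dots,\theta_n\}$.

**Theorem 2.** There are estimators $\hat\theta^{(1)},\hat\theta^{(2)}$, depending only on $n$ and $d$, such that for all $n\ge1$, $\theta\in(\mathbb R^d)^n$ and $s>0$,
$$\operatorname{Reg}(\hat\theta^{(1)};\theta)\le C_d(\log en)^{d+1}\,\mathcal N\big(\theta,\sqrt{\log en}\big),$$
$$\operatorname{Reg}(\hat\theta^{(2)};\theta)\le C_{d,s}\Big(\sum_i(1+|\theta_i|)^s\Big)^{d/(d+s)}.$$

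### Method

Our method resembles an algorithm of Yao, Nitanda, Chen and Yang [YNCY], who compute a regularized mixture likelihood estimator of a density flow. They linearize the likelihood at an inexact iterate, in the linear structure of measures, and take an explicit step with a Kullback–Leibler penalty. To control the inexactness, they use the fact that this divergence is locally the Fisher–Rao metric.

Our estimator is a single step of a similar kind. We take it on mixture densities and replace the penalty by its Fisher–Rao quadratic form, which makes it a one-step estimator in Le Cam's sense. Its covariance is at most about $I/n$ in that metric, so its regret is controlled by the *trace* of a Dirichlet form. A regret–Hellinger inequality instead pays the dimension times the operator norm. The trace is nearly independent of the starting point (Lemma 3), and the same trace gives the lower bound.

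Weighted polynomial spaces, and integration by parts in them, were brought to this problem by [CW]. Other borrowed ideas are credited where they are used.

## 2. Preliminaries

Constants $C,c$ may depend on $d$ and on parameters that are held fixed, but not on $n,h,\theta$. Estimators may be randomized. Averaging over the randomization can only reduce their risk.

Let $Z\sim N(0,I_d)$ have density $\varphi$, and write $L^r=L^r(\varphi)$. We have
$$\mathbb Ee^{|Z|^2/4}=2^{d/2},\qquad \mathbb P(|Z|>u)\le2^{d/2}e^{-u^2/4}.\tag{2}$$
For a finite signed measure $\nu$, put $p_\nu(x)=\int e^{\theta\cdot x-|\theta|^2/2}d\nu(\theta)$. A prior $G$ has marginal density $f_G=\varphi p_G$ and Bayes rule $m_G=\nabla p_G/p_G$. A rule $t:\mathbb R^d\to\mathbb R^d$ has excess Bayes risk
$$\ell_G(t)=\int|t-m_G|^2f_G.$$
If $G\in\mathcal P(B_h)$, then $|m_G|\le h$, so $\log p_G$ is $h$-Lipschitz. Jensen's inequality also gives
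$$\|1/p_G\|_{L^r}\le e^{(r+1)h^2/2}.\tag{3}$$

For a positive function $w$, define
$$\langle u,v\rangle_w=\int u\cdot v\,\frac{\varphi}{w},\qquad \|u\|_w^2=\langle u,u\rangle_w.$$
This is the Fisher–Rao metric at $w\varphi$, applied to the perturbations $u\varphi$ and $v\varphi$.

Let $P_k$ be the space of polynomials of degree at most $k$. It is spanned by the Hermite polynomials $H_\beta$, $|\beta|\le k$, normalized by $\|H_\beta\|_{L^2}^2=\beta!$. Put
$$D_k=\dim P_k=\binom{k+d}{d},\qquad T_k=\sum_{|\beta|\le k}|\beta|=\frac{d}{d+1}kD_k\sim c_dk^{d+1}.$$
Gaussian hypercontractivity [J, Ch. 5] states that $\|q\|_{L^4}\le3^{k/2}\|q\|_{L^2}$ for $q\in P_k$. Combining it with $\|q\|_{L^2}\le\|q\|_{L^1}^{1/3}\|q\|_{L^4}^{2/3}$ and Cauchy–Schwarz gives
$$\|q\|_{L^4}^2\le27^k\|q\|_{L^1}^2\le27^k\|q\|_w^2\int w\varphi.\tag{4}$$

**Lemma 3 (trace).** Suppose $\log w$ is $h$-Lipschitz. Let $(q_j)$ be an orthonormal basis of $P_k$ for $\langle\cdot,\cdot\rangle_w$, and put $T(w)=\sum_j\|\nabla q_j\|_w^2$. Then
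$$\big|\sqrt{T(w)}-\sqrt{T_k}\big|\le h\sqrt{D_k}.$$

*Proof.* The operator $\mathcal L=-\Delta+x\cdot\nabla$ satisfies $\mathcal LH_\beta=|\beta|H_\beta$. It therefore preserves $P_k$ and has trace $T_k$ there. A trace does not depend on the inner product, so $\sum_j\langle q_j,\mathcal Lq_j\rangle_w=T_k$. Integration by parts gives
$$\|\nabla q_j\|_w^2=\langle q_j,\mathcal Lq_j\rangle_w+\langle q_j\nabla\log w,\nabla q_j\rangle_w.$$
Summing and applying Cauchy–Schwarz yields $|T(w)-T_k|\le h\sqrt{D_kT(w)}$. Divide by $\sqrt{T(w)}+\sqrt{T_k}$. ∎

Write $p_\nu^{(k)}=\sum_{|\beta|\le k}\big(\int\theta^\beta d\nu\big)H_\beta/\beta!$ for the Hermite truncation of $p_\nu$.

**Lemma 4 (truncation).** Let $h\ge1$, $k\ge12h^2$ and $G\in\mathcal P(B_h)$. Let $\nu$ be a signed measure on $B_h$. Then $E=p_\nu-p_\nu^{(k)}$ satisfies
$$\|E\|_{p_G}+\|\nabla E\|_{p_G}\le|\nu|(B_h)\,(14h^2/k)^{k/2}.$$

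*Proof.* By the triangle inequality we may take $\nu=\delta_\theta$. The component $g_j=\sum_{|\beta|=j}\theta^\beta H_\beta/\beta!$ satisfies $\nabla g_j=\theta g_{j-1}$. By hypercontractivity, $\|g_j\|_{L^4}\le a_j:=(3h^2)^{j/2}/\sqrt{j!}$. For $j\ge k$ we have $a_{j+1}\le a_j/2$, so
$$\|E\|_{L^4}+\|\nabla E\|_{L^4}\le3ha_k\le 3h(3eh^2/k)^{k/2}.$$
By (3), $\|u\|_{p_G}\le e^{3h^2/4}\|u\|_{L^4}$. Finally, $3he^{3h^2/4}\le e^{3h^2}\le e^{k/4}$ and $3e^{3/2}<14$. ∎

## 3. Upper bounds for means in a ball

Throughout this section,
$$0<\varepsilon\le\tfrac14,\quad n\ge2/\varepsilon,\quad L\ge\max(1,\log n),\quad1\le h\le\sqrt L,\quad\theta\in B_h^n.$$
We write $p,f,m,\ell$ for the objects associated with $G_\theta$, and put $B=B_{4\sqrt L}$.

### 3.1 Random splitting

Partition $\{1,\dots,n\}$ uniformly at random into sets $S_0,S_1,S_2$ of sizes $N_0=N_2=\lfloor\varepsilon n\rfloor$ and $N_1=n-2N_0$. For $a=1,2$, let $p_a$ be the average of $p_{\delta_{\theta_i}}$ over $i\in S_a$.

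The variance bound for sampling without replacement gives, pointwise,
$$\mathbb E(p_a-p)^2\le\frac1{N_an}\sum_ip_{\delta_{\theta_i}}^2\le\frac p{N_a}\max_ip_{\delta_{\theta_i}}.$$
The same bound holds for the gradients with an extra factor $h^2$. Since $\int\sup_{|y|\le h}\varphi(x-y)\,dx\le Ch^d$, we obtain
$$\mathbb E\|p_a-p\|_p^2\le Ch^d/n,\qquad\mathbb E\|\nabla(p_a-p)\|_p^2\le Ch^{d+2}/n.\tag{5}$$

**Lemma 5.** Let $t$ be a rule constructed from the observations in $S_0$ and $S_1$, with $|t|\le b$ and $b\ge h$. For each $i$, draw the partition conditionally on $i\in S_2$ and set $\hat\theta_i=t(X_i)$. Then
$$\operatorname{Reg}(\hat\theta;\theta)\le\Big(\sqrt{n\mathbb E\ell(t)}+Cbh^{d/2}\Big)^2,$$
where $\mathbb E\ell(t)$ is computed under the unconditioned partition.

*Proof.* The risk is $(n/N_2)\,\mathbb E\sum_{i\in S_2}|t(X_i)-\theta_i|^2$. The same expression with $m$ in place of $t$ equals $n\operatorname{mmse}(G_\theta)$. Given the partition, $t$ is independent of the observations in $S_2$. Hence
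$$\frac{\operatorname{Reg}(\hat\theta;\theta)}n=\mathbb E\int\big[|t-m|^2p_2+2(t-m)\cdot(mp_2-\nabla p_2)\big]\varphi.$$
Put $v=p_2-p$. Since $mp=\nabla p$ and $|t-m|\le2b$, the integral is at most
$$\ell(t)+\sqrt{\ell(t)}\,\big(4b\|v\|_p+2\|\nabla v\|_p\big).$$
Apply Cauchy–Schwarz and (5). ∎

### 3.2 An inexact starting point

**Lemma 6.** From the observations in $S_0$ one can construct $w>0$ such that $\log w$ is $h$-Lipschitz and the event
$$\mathcal A=\big\{p\le e^\varepsilon w\text{ on }\mathbb R^d,\ \ w\varphi\le e^\varepsilon(f+\tau)\text{ on }B\big\}$$
has probability at least $1-Ce^{-2L}$. Here $\tau$ is a known number with $0<\tau\le CL^{1+d/2}/n$.

*Proof.* Put $\eta=\varepsilon/4$. Tile $\mathbb R^d$ by cubes of side $\delta=\eta/(6\sqrt{dL})$, and keep the at most $CL^d$ cubes that meet $B$. On each of them, $\log f$ and $\log\varphi$ oscillate by at most $\eta$. Also, $h$ times the diameter is at most $\eta$.

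Let $Y_z$ count the observations of $S_0$ in the cube with center $z$. Its mean is $\mu_z=N_0\int_{\rm cube}f$. Let $\pi_i$ be the probability that $X_i$ lies in this cube. Maclaurin's inequality gives, for all real $\lambda$,
$$\mathbb Ee^{\lambda Y_z}=\mathbb E\prod_{i\in S_0}\big(1+\pi_i(e^\lambda-1)\big)\le e^{\mu_z(e^\lambda-1)}.$$
Apply Markov's inequality with $\lambda=\pm\eta$. With probability at least $1-CL^de^{-3L}$, every $z$ satisfies
$$e^{-\eta}\mu_z\le Y_z+3L/\eta\le e^\eta\mu_z+6L/\eta.$$
Define
$$w_z=\frac{Y_z+3L/\eta}{N_0\delta^d\varphi(z)},\qquad w(x)=\min_zw_ze^{h|x-z|},\qquad\tau=\frac{6L}{\eta N_0\delta^d}.$$
Then $\log w$ is $h$-Lipschitz. On the event above, $w_z\ge e^{-2\eta}p(z)$. Since $\log p$ is $h$-Lipschitz, this gives $w\ge e^{-2\eta}p$ everywhere. For $x$ in the cube with center $z$,
$$w(x)\varphi(x)\le e^{2\eta}w_z\varphi(z)\le e^{4\eta}(f(x)+\tau).\qquad∎$$

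### 3.3 One Fisher–Rao step

Consider the objective $q\mapsto-N_1^{-1}\sum_{i\in S_1}\log q(X_i)+\int q\varphi$. Linearize it at $w$, add the penalty $\frac12\|q-w\|_w^2$, and minimize over $P_k$. If $(q_j)$ is orthonormal in $P_k$ for $\langle\cdot,\cdot\rangle_w$, the minimizer is
$$\hat p=\sum_j\Big(\frac1{N_1}\sum_{i\in S_1}\frac{q_j(X_i)}{w(X_i)}\Big)q_j.$$
For $b\ge h$, write $[u]_w=\|\nabla u\|_w+3b\|u\|_w$. Put $A_\varepsilon=e^\varepsilon((1-2\varepsilon)^{-2}+\varepsilon)$, which tends to $1$ as $\varepsilon\to0$.

**Lemma 7.** Suppose $k\ge12h^2$ and $(14h^2/k)^k\le\varepsilon/n$. Then $\hat p-p=U+V$, where $U\in P_k$ and
$$n\,\mathbb E\big(1_{\mathcal A}[U]_w^2\big)\le A_\varepsilon\big(\sqrt{T_k}+4b\sqrt{D_k}\big)^2,\qquad n\,\mathbb E[V]_p^2\le Cb^2h^d.$$

*Proof.* Put $E=p_1-p_1^{(k)}$, $U=\hat p-p_1^{(k)}$ and $V=(p_1-p)-E$. The bound on $V$ follows from (5) and Lemma 4.

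Condition on the partition and on the observations in $S_0$, and suppose $\mathcal A$ holds. The coefficient vector of $U$ in the basis $(q_j)$ has mean $(\langle q_j,E\rangle_w)_j$. By Bessel's inequality and Lemma 4, the squared length of this mean is at most $e^\varepsilon\|E\|_p^2\le e^\varepsilon\varepsilon/n$.

We have $p_1\le(n/N_1)p\le(n/N_1)e^\varepsilon w$. The covariance matrix of the coefficient vector is therefore at most
$$\frac1{N_1}\Big(\int q_jq_l\frac{p_1\varphi}{w^2}\Big)_{j,l}\preceq\frac{e^\varepsilon n}{N_1^2}I.$$
Its second-moment matrix is thus at most $(A_\varepsilon/n)I$. So the conditional means of $\|U\|_w^2$ and $\|\nabla U\|_w^2$ are at most $A_\varepsilon D_k/n$ and $A_\varepsilon T(w)/n$. Lemma 3 and Minkowski's inequality finish the proof. ∎

### 3.4 The decision rule

Given a smooth function $\gamma\ge0$, let $t(x)$ be the Euclidean projection of $\nabla(\hat p+\gamma)/(\hat p+\gamma)$ onto $B_b$. Set $t(x)=0$ where the denominator vanishes.

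Put $u=\hat p-p$ and $m^+=\nabla(p+\gamma)/(p+\gamma)$. Projection is a contraction, so wherever $|m^+|\le b$ we have $|\hat p+\gamma|\,|t-m^+|\le|\nabla u-m^+u|$. Adding $|u|\,|t-m^+|\le2b|u|$ gives
$$(p+\gamma)\,|t-m^+|\le|\nabla u|+3b|u|.\tag{6}$$

**Proposition 8.** Let $L=\log n$, $1\le h=o(\sqrt L)$ and $\Lambda=\log(L/h^2)$. There is an estimator with values in $B_h^n$ whose regret is at most $(c_d+o(1))(L/\Lambda)^{d+1}$, uniformly on $B_h^n$.

*Proof.* Fix $\varepsilon$, and take $\gamma=0$, $b=h$ and $k=\lceil(1+\varepsilon)L/\Lambda\rceil$. Since $\Lambda\to\infty$, we have $h^2=o(k)$, $k=o(L)$ and
$$(14h^2/k)^k\le e^{-k(\Lambda-\log(14\Lambda))}=n^{-1-\varepsilon+o(1)}.$$
Lemma 7 therefore applies for large $n$.

We claim that on $\mathcal A$,
$$\|q\|_p^2\le(e^\varepsilon+o(1))\|q\|_w^2\quad\text{for all }q\in P_k.\tag{7}$$
On $B_{\sqrt L}$ we have $f\ge n^{-1/2-o(1)}$, which is much larger than $\tau$. Thus $w\le(e^\varepsilon+o(1))p$ there.

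For the complement, first note that $\int w\varphi\le w(0)\,\mathbb Ee^{h|Z|}\le Ce^{h^2}$. Hölder's inequality and (2)–(4) then give
$$\int_{|x|>\sqrt L}\frac{q^2\varphi}p\le\|q\|_{L^4}^2\|1/p\|_{L^4}\,\mathbb P(|Z|>\sqrt L)^{1/4}\le C\,27^ke^{7h^2/2}n^{-1/16}\|q\|_w^2.$$
The prefactor tends to zero because $k$ and $h^2$ are $o(L)$. This proves (7).

By (6), $\sqrt{\ell(t)}\le[U]_p+[V]_p$. Apply (7) to $U$ and to its partial derivatives, and use Lemma 7. Off $\mathcal A$, use $\ell(t)\le4h^2$. Since $h^2D_k+h^{d+2}=o(T_k)$, we obtain
$$n\mathbb E\ell(t)\le(e^\varepsilon A_\varepsilon+o(1))T_k.$$
By Lemma 5, the regret obeys the same bound. Now let $\varepsilon\to0$ sufficiently slowly. ∎

**Proposition 9.** For all $n\ge1$ and $h\ge\max(1,\sqrt{\log n})$, there is an estimator with values in $B_{4h}^n$ whose regret is at most $C_dh^{2d+2}$ on $B_h^n$.

*Proof.* For $n<8$, use $\hat\theta=0$. Otherwise take
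$$L=h^2,\quad\varepsilon=\tfrac14,\quad b=4h,\quad k=\lceil40L\rceil,\quad\gamma=\tau/\varphi.$$
Then $(14h^2/k)^k\le e^{-40L}\le\varepsilon/n$, so Lemma 7 applies. By Lemma 6 and (2), the event $\mathcal A^c$ and the region $B^c$ together contribute at most $CLe^{-2L}\le C/n$ to $\mathbb E\ell(t)$.

Here $m^+=(fm+\tau x)/(f+\tau)$, so $|m^+|\le b$ on $B$. On $\mathcal A$ we also have $1/(p+\gamma)\le\min(e^\varepsilon/w,1/p)$ on $B$. By (6) and Lemma 7,
$$\mathbb E\Big(1_{\mathcal A}\int_B|t-m^+|^2f\Big)\le\mathbb E\Big(1_{\mathcal A}\big(e^{\varepsilon/2}[U]_w+[V]_p\big)^2\Big)\le CL^{d+1}/n.$$

It remains to bound the cost of the floor $\tau$, a regularization that goes back to Zhang [Z]. We have $m^+-m=-\tau\nabla\log f/(f+\tau)$. Also $\Delta\log f\ge-d$, because $\log p$ is convex. Integration by parts gives
$$\int|m^+-m|^2f=\int\nabla\log f\cdot\nabla\frac{\tau f}{f+\tau}\le d\int\frac{\tau f}{f+\tau}\le d\Big(\tau\operatorname{vol}(B)+\int_{B^c}f\Big)\le\frac{CL^{d+1}}n.$$
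Hence $n\mathbb E\ell(t)\le CL^{d+1}$, and Lemma 5 completes the proof. ∎

## 4. Unbounded means

We reduce to local problems by grouping noisy copies of the observations. The conditioning identity we use is the one behind data fission [LDWR].

Tile $\mathbb R^d$ by congruent cubes $Q$ with centers $c_Q$. Let $W_i=X_i+Z_i$, where the $Z_i$ are independent standard Gaussians. Put
$$I_Q=\{i:W_i\in Q\},\qquad\zeta_i=W_i-\theta_i\sim N(0,2I_d).$$
Given $W$, the $X_i$ are independent with laws $N((\theta_i+W_i)/2,I_d/2)$. For $i\in I_Q$, the variables $Y_i=\sqrt2(X_i-c_Q)$ therefore form a unit-variance compound problem with means
$$\vartheta_i=\frac{\theta_i+W_i-2c_Q}{\sqrt2}=\sqrt2(W_i-c_Q)-\frac{\zeta_i}{\sqrt2}.\tag{8}$$

**Lemma 10.** In each nonempty group, apply an estimator $\hat\vartheta_Q$ to $(Y_i)_{i\in I_Q}$. Let $z_Q(x)=\mathbb E[x+Z\mid x+Z\in Q]$, and set
$$\hat\theta_i=\sqrt2\,\hat\vartheta_i+2c_Q-z_Q(X_i)\qquad(i\in I_Q).$$
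Then $\operatorname{Reg}(\hat\theta;\theta)\le2\,\mathbb E\sum_Q\operatorname{Reg}(\hat\vartheta_Q;\vartheta_Q)$, where the regrets on the right are conditional on $W$.

*Proof.* Let $\mathcal F$ be generated by $X$, the groups, and the internal randomization of the local estimators. For $i\in I_Q$ we have $\mathbb E[W_i\mid\mathcal F]=z_Q(X_i)$.

For an $\mathcal F$-measurable $a_i$, put $a_i'=(a_i+z_Q(X_i)-2c_Q)/\sqrt2$. By (8) and orthogonality,
$$2\,\mathbb E|a_i'-\vartheta_i|^2=\mathbb E|a_i-\theta_i|^2+\mathbb E\big|W_i-\mathbb E[W_i\mid\mathcal F]\big|^2.$$
Apply this with $a_i=\hat\theta_i$ and with $a_i=m_{G_\theta}(X_i)$, subtract, and sum over $i$. In the first case $a_i'=\hat\vartheta_i$. In the second case $a_i'$ is the same function of $Y_i$ for all $i\in I_Q$. Its conditional risk on that group is thus at least $|I_Q|\operatorname{mmse}(G_{\vartheta_Q})$. ∎

### Proof of Theorem 2

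*The first estimator.* Let $L=\log en$ and use cubes of side $\sqrt L$. In each group use Proposition 9 with $h=(\sqrt d+6)\sqrt L$.

By (2), the event $\max_i|\zeta_i|\le8\sqrt L$ fails with probability at most $Cne^{-8L}$. When it holds, (8) gives $|\vartheta_i|\le h$ for all $i$, and there are at most $C\mathcal N(\theta,\sqrt L)$ nonempty groups. Each has regret at most $CL^{d+1}$.

In all cases, the sum of the local regrets is at most $\sum_i(5h+|\zeta_i|)^2$. By Cauchy–Schwarz, the exceptional event contributes at most $CnL(ne^{-8L})^{1/2}\le C$. Lemma 10 gives the first bound.

*The second estimator.* Use unit cubes, and apply the first estimator within each group. Put $\Sigma_Q=\sum_{i\in I_Q}e^{|\zeta_i|}$, which is either $0$ or at least $1$. By (8), a nonempty group has regret at most
$$C(\log e|I_Q|)^{d+1}\big(1+\max_{i\in I_Q}|\zeta_i|\big)^d\le C(1+\log\Sigma_Q)^{2d+1}.$$
Fix $0<\rho<d/(d+s)$. The last expression is at most $C\Sigma_Q^\rho\le C\Sigma_Q$. With $v_Q=\mathbb E\Sigma_Q$, Jensen's inequality and Lemma 10 give
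$$\operatorname{Reg}(\hat\theta^{(2)};\theta)\le C\sum_Q\min(v_Q,v_Q^\rho).$$
Define $R\ge1$ by $R^{d+s}=\sum_i(1+|\theta_i|)^s$. Then
$$\sum_Qv_Q(1+|c_Q|)^s\le C\sum_i\mathbb E\big[e^{|\zeta_i|}(1+|\theta_i|+|\zeta_i|)^s\big]\le CR^{d+s}.$$
Hence $\sum_{|c_Q|>R}v_Q\le CR^d$. For the remaining cubes, Hölder's inequality gives
$$\sum_{|c_Q|\le R}v_Q^\rho\le CR^{(d+s)\rho}\Big(\sum_{|c_Q|\le R}(1+|c_Q|)^{-s\rho/(1-\rho)}\Big)^{1-\rho}\le CR^d.\qquad∎$$

### Upper bounds in Theorem 1

Part (a) follows from Proposition 8 and (1). Part (d) follows from Theorem 2, (1) and Jensen's inequality.

For (b) and (c), put $L=\log n$ and $h=\sigma(5L)^{1/\alpha}$. If $G_\theta\in\mathcal E_\alpha$, then $\theta\in B_h^n$. If the means are i.i.d. from $G\in\mathcal E_\alpha$, this holds with probability at least $1-2n^{-4}$.

For $\alpha>2$, use Proposition 8, noting that $\Lambda\sim(1-2/\alpha)\log L$. The loss is at most $\sum_i(h+|\theta_i|)^2$, whose root mean square is $O(nL)$. The exceptional event thus contributes $o(1)$ in (1).

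For $\alpha\le2$, use $\hat\theta^{(1)}$. The covering number is at most $CL^{d/\alpha-d/2}$ on $B_h^n$, and it is always at most $n$. This gives (c).

## 5. Lower bounds

In this section $L=\log n$. For a distribution $\Pi$ on priors, define
$$\mathcal B_n(\Pi)=n\inf_t\mathbb E\,\ell_G(t),$$
where $G\sim\Pi$ and $t$ is constructed from $n$ independent observations from $f_G$. Each $\hat\theta_i$ is a rule built from the other $n-1$ observations and evaluated at $X_i$. Hence the $\Pi$-average EB regret of every estimator is at least $\mathcal B_n(\Pi)$.

### 5.1 The trace is unavoidable

Like [PW], we perturb a prior linearly. To obtain the exact constant we use the van Trees argument [GL].

**Proposition 11.** Fix $K\ge\sqrt d$. There is $C_1=C_1(d,K)$ with the following property. Let $h\ge1$, $\omega\in(0,1]$ and $k$ depend on $n$, with
$$k\to\infty,\qquad k\ge C_1h^2,\qquad(C_1k/h^2)^k\le\omega^2n.$$
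Let $\mu$ be uniform on $[-h/K,h/K]^d\subset B_h$, and put $G_0=(1-\omega)\delta_0+\omega\mu$. For large $n$ there is a $\Pi$, supported on priors $G\le(1+o(1))G_0$, such that
$$\mathcal B_n(\Pi)\ge(1-o(1))\big(\sqrt{T_k}-3h\sqrt{D_k}\big)^2\ge T_k/5.$$

*Proof.* Write $a=h/K$, $p_0=p_{G_0}$, $D=D_k$ and $\|\cdot\|=\|\cdot\|_{p_0}$. Let $(q_j)$ be an orthonormal basis of $P_k$ for this norm.

*Step 1: realize each $q_j$ by matching moments.* Write $q_j=\sum_\beta y_\beta H_\beta/\beta!$, with $y_\beta=0$ for $|\beta|>k$. By (4), $\sum_\beta y_\beta^2/\beta!\le27^k$. Define a linear functional $F$ on $P_{2k}$ by $F(\theta^\beta)=y_\beta$. Since $k\ge a^2$, and $\beta!\le k^{|\beta|}$ for $|\beta|\le k$,
$$|F((\theta/a)^\beta)|\le(27k/a^2)^{k/2}.$$

Let $\psi_\beta$, $|\beta|\le2k$, be the orthonormal product Legendre polynomials for $\mu$. By the three-term recurrence, the absolute coefficients of $\psi_\beta$ in the variable $\theta/a$ sum to at most $6^{|\beta|}$. Put $g_j=\sum_\beta F(\psi_\beta)\psi_\beta$. Then $g_j\mu$ has moments $y_\beta$ up to degree $2k$. On the cube,
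$$|g_j|\le(2k+1)^d6^{4k}(27k/a^2)^{k/2}\le M:=(C_2k/h^2)^{k/2}$$
for some $C_2=C_2(d,K)\ge1$.

Take $C_1=196C_2$. Lemma 4 at degree $2k$ gives $p_{g_j\mu}=q_j+E_j$ with
$$\|E_j\|+\|\nabla E_j\|\le M(7h^2/k)^k\le2^{-k}.$$

*Step 2: preserve total mass.* Put $b_j=\int g_j\,d\mu=\int q_j\varphi=\langle q_j,p_0\rangle_{p_0}$. Since $\|p_0\|=1$, we have $\sum_jb_j^2\le1$. Let
$$\nu_j=g_j\mu-b_jG_0,\qquad u_j=p_{\nu_j}=q_j+E_j-b_jp_0.$$
The measure $\nu_j$ has mass zero, so $u_j$ is the orthogonal projection of $q_j+E_j$ onto $p_0^\perp$. Hence, for all $\xi\in\mathbb R^D$,
$$\Big\|\sum_j\xi_ju_j\Big\|\le(1+2^{-k}\sqrt D)\,|\xi|.\tag{9}$$
By Lemma 3 and $\|\nabla p_0\|\le h$,
$$\Big(\sum_j\|\nabla u_j\|^2\Big)^{1/2}\ge\sqrt{T_k}-h\sqrt D-2^{-k}\sqrt D-h.\tag{10}$$

*Step 3: define $\Pi$.* Let $\delta=k/\sqrt n$. Take independent $\xi_j$ with density $\delta^{-1}\cos^2(\pi\xi_j/(2\delta))$ on $[-\delta,\delta]$, and put $G_\xi=G_0+\sum_j\xi_j\nu_j$. Then
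$$|dG_\xi/dG_0-1|\le\eta:=2D\delta M/\omega\le2Dk\,14^{-k}\to0.$$
So $G_\xi$ is a probability measure for large $n$. Let $\Pi$ be its law, and write $p_\xi,m_\xi$ for $p_{G_\xi},m_{G_\xi}$. Note that $|p_\xi/p_0-1|\le\eta$.

*Step 4: bound the Bayes risk.* Let $S$ be the gradient in $\xi$ of the log joint density of $\xi$ and the $n$ observations. The density of each $\xi_j$ has Fisher information $\pi^2/\delta^2$. By (9), $\mathbb ESS^\top\preceq\lambda I$, where
$$\lambda=\frac{n(1+2^{-k}\sqrt D)^2}{1-\eta}+\frac{\pi^2}{\delta^2}=(1+o(1))n.$$
We may assume $|t|\le h$. For each $x$, integration by parts in $\xi_j$ gives $\mathbb E[(t(x)-m_\xi(x))S_j]=\mathbb E\,\partial_{\xi_j}m_\xi(x)$. By Cauchy–Schwarz in each coordinate,
$$\mathbb E|t(x)-m_\xi(x)|^2\ge\lambda^{-1}\sum_j|\mathbb E\,\partial_{\xi_j}m_\xi(x)|^2.$$
Now $\partial_{\xi_j}m_\xi=(\nabla u_j-m_\xi u_j)/p_\xi$, so
$$p_0\,|\mathbb E\,\partial_{\xi_j}m_\xi|\ge\frac{|\nabla u_j|}{1+\eta}-\frac{h|u_j|}{1-\eta}.$$
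Integrate, using $f_{G_\xi}\ge(1-\eta)\varphi p_0$ and the triangle inequality:
$$\sqrt{\frac{\lambda\,\mathbb E\ell_{G_\xi}(t)}{1-\eta}}\ge\frac{(\sum_j\|\nabla u_j\|^2)^{1/2}}{1+\eta}-\frac{h(\sum_j\|u_j\|^2)^{1/2}}{1-\eta}.$$
By (9) and (10), the right side is at least $(\sqrt{T_k}-3h\sqrt D)/(1+\eta)$ for large $n$. Finally, $T_k\ge kD/2\ge36h^2D$, which gives the last claimed inequality. ∎

### 5.2 EB lower bounds in Theorem 1

Put $\Psi=e^{(|\theta|/\sigma)^\alpha}$ for $\mathcal E_\alpha$, and $\Psi=1+(|\theta|/\sigma)^s$ for $\mathcal M_s$. Each class is defined by $\int\Psi\,dG\le2$. We take $K=\sqrt d$ unless stated otherwise.

**Parts (a) and (b).** Suppose $1\le h=o(\sqrt L)$, and put $\Lambda=\log(L/h^2)$. Fix $\varepsilon\in(0,1)$, and take $\omega=n^{-\varepsilon/2}$ and $k=\lfloor(1-\varepsilon)L/\Lambda\rfloor$. Then $k/h^2\to\infty$, and for large $n$,
$$(C_1k/h^2)^k\le e^{k\Lambda}\le\omega^2n.$$
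Proposition 11 gives $\mathcal B_n(\Pi)\ge(c_d-o(1))((1-\varepsilon)L/\Lambda)^{d+1}$. Letting $\varepsilon\to0$ proves (a) for balls. For general $\Theta$, translate so that $0$ is an interior point, and take $h=1$ and $K$ large.

For (b), take $h=\sigma(\varepsilon L/4)^{1/\alpha}$. Then $\Psi\le n^{\varepsilon/4}$ on $B_h$, so $\int\Psi\,dG\le1+o(1)$ on the support of $\Pi$. Also $\Lambda\sim(1-2/\alpha)\log L$, which gives the stated constant.

**Part (c), $\alpha=2$.** Take $h^2=cL$, $k=\lceil C_1h^2\rceil$ and $\omega=n^{-1/4}$. For small $c\in(0,1)$ we have $(C_1k/h^2)^k\le(2C_1^2)^k\le\sqrt n$, and $\Psi\le n^{1/8}$ on $B_h$. Thus $\int\Psi\,dG\le1+o(1)$ and $\mathcal B_n(\Pi)\gtrsim L^{d+1}$.

**Part (c), $\alpha<2$.** Let $N=\lceil2\sqrt n\rceil$. The preceding case supplies a distribution $\Pi'$ on $\mathcal P(B_{\sqrt L})$ with $\mathcal B_N(\Pi')\gtrsim L^{d+1}$.

Put $R=\sigma(L/4)^{1/\alpha}$. Choose $J\asymp L^{d/\alpha-d/2}$ points $z_j\in B_{R-\sqrt L}$ at distance at least $20\sqrt L$ from each other and from $0$. Let $G_j$ be independent draws from $\Pi'$, translated by $z_j$. Let $\Pi$ be the law of
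$$G=(1-Jn^{-1/2})\delta_0+n^{-1/2}\sum_jG_j.$$
Then $\Psi\le n^{1/4}$ on the support of $G$, and $\int\Psi\,dG\le1+o(1)$.

For $|x-z_j|\le4\sqrt L$, the support of $G_j$ lies within $5\sqrt L$ of $x$, while all other mass is at distance at least $15\sqrt L$. The posterior probability of the other components is therefore at most $n^{-99}$. Hence $|m_G(x)-m_{G_j}(x)|\le1/n$ for large $n$.

Let $t_j$ be the projection of $t$ onto $z_j+B_{\sqrt L}$. On the ball $|x-z_j|\le4\sqrt L$ we get $|t-m_G|^2\ge\frac12|t_j-m_{G_j}|^2-n^{-2}$. By (2), the complement of this ball contributes $O(n^{-2})$ to $\ell_{G_j}(t_j)$. The balls are disjoint, so
$$\ell_G(t)\ge n^{-1/2}\sum_j\big(\tfrac12\ell_{G_j}(t_j)-Cn^{-2}\big).$$
With probability at least $1/2$, at most $N$ observations come from component $j$. Given the component labels, the other observations are independent of $G_j$. Therefore $\mathbb E\ell_{G_j}(t_j)\ge\mathcal B_N(\Pi')/(2N)$, and
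$$\mathcal B_n(\Pi)\gtrsim JL^{d+1}\asymp L^{1+d/2+d/\alpha}.$$

**Part (d).** We use separated rare atoms, in the spirit of [SW]. Let $R=cn^{1/(d+s)}$, and let $A$ be a large constant. Consider the $J\asymp R^d$ sites $z\in A\mathbb Z^d$ with $R/2\le|z|\le R$. With independent uniform signs $\xi_z$, let $\Pi$ be the law of
$$G=(1-J/n)\delta_0+n^{-1}\sum_z\delta_{z+\xi_ze_1}.$$
For small $c$ we have $\int\Psi\,dG\le3/2$. Also $\Psi\le Cn^{s/(d+s)}$ on the support.

For $|x-z|\le1$ we have $f_G(x)\ge(2\pi)^{-d/2}e^{-2}/n$. If $A$ and $n$ are large, then
$$|m_G(x)-z-\xi_ze_1|\le e^2\Big(\sum_{v\in A\mathbb Z^d\setminus\{0\}}(|v|+2)e^{-(|v|-2)^2/2}+n(R+1)e^{-(R/2-1)^2/2}\Big)\le\frac12.$$
With probability $(1-1/n)^n\ge1/4$, no observation comes from site $z$. Given this event, $t$ is independent of $\xi_z$. So with conditional probability at least $1/2$ we have $(t(x)-z)\cdot\xi_ze_1\le0$, and then $|t(x)-m_G(x)|\ge1/2$. Integrating over the $J$ disjoint unit balls gives $\mathcal B_n(\Pi)\gtrsim J\asymp n^{d/(d+s)}$.

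### 5.3 Compound lower bounds

For (a), inequality (1) gives $R_n^{\rm C}\ge R_n^{\rm EB}$.

In (b)–(d), for large $n$, every prior used above is supported in $B_n$ and satisfies $\int\Psi\,dG\le3/2$. On its support, $\Psi\le n^{1-c}$ for some fixed $c>0$. Bernstein's inequality gives
$$\mathbb P_G(G_\theta\notin\mathcal G)\le e^{-c'n^c}.$$
Take any estimator, and let $r_n$ be its worst compound regret over $\mathcal G$. Project each of its coordinates onto $B_n$. For $\theta\in B_n^n$ this does not increase the loss, and it makes the loss at most $4n^3$. By (1),
$$\mathcal B_n(\Pi)\le\max(r_n,0)+4n^3e^{-c'n^c}.$$
Since $\mathcal B_n(\Pi)\to\infty$, it follows that $R_n^{\rm C}\ge\mathcal B_n(\Pi)-o(1)$. This completes the proof of Theorem 1. ∎
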